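# A short proof of saturation for the orthogonal and symplectic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sam proved that 2 is a saturation factor for the special orthogonal and symplectic groups. We deduce this, for any number of tensor factors, from Littelmann's tensor product rule by one maximization and one lemma on the Bruhat order. The argument works for every root system. It also lowers the Kapovich–Millson saturation factor from $k_\Phi^2$ to $k_\Phi$.

## 1. Introduction

We work over an algebraically closed field of characteristic 0. Fix dominant weights $\lambda^1,\dots,\lambda^r$ of a connected reductive group $G$, and put
$$\operatorname{Inv}(d)=(V_{d\lambda^1}\otimes\cdots\otimes V_{d\lambda^r})^G .$$

**Theorem 1** (Sam [S, Theorem 1.1]). *Let $G$ be a special orthogonal or symplectic group. If $\operatorname{Inv}(N)\neq0$ for some $N\ge1$, then $\operatorname{Inv}(2)\ne0$.*

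### Previous work

For $GL(n)$ the factor is 1, by Knutson–Tao [KT] and Derksen–Weyman [DW]. For other groups the main results are the following.

* Kapovich and Millson [KM] obtain the factor $k_\Phi^2$ for simple $G$ when $\sum\lambda^j$ lies in the root lattice. Here $k_\Phi$ is the least common multiple of the coefficients of the highest root, so the factor is 4 in types B, C and D. They combine Littelmann paths with Euclidean buildings and the results of [KLM].
* Belkale and Kumar [BK] prove Theorem 1 for $Sp(2n)$ and $SO(2n+1)$, using [KT] and intersection theory for isotropic flags. Hong and Shen [HS] obtain the factor 2 for $\mathrm{Spin}(2n+1)$ under the root lattice condition, using [KT], geometric Satake and tropical parametrizations.
* Sam [S] treats all cases of Theorem 1. He proves a spanning theorem for semi-invariants of symmetric quivers and extends Schofield's theory to certain quivers with relations.
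* A 2026 preprint of OpenAI [O] proves the factor 1 for $\mathrm{Spin}(2n)$ and $r=3$ under the root lattice condition. This implies Theorem 1 for $SO(2n)$ and $r=3$. It is sharper in that case, and we do not recover it. Its proof uses triangles in symmetric spaces, extremal paths, a type D deformation argument, explicit intertwiners and preprojective modules.

### What is new

Apart from textbook facts about Weyl groups, our proof uses only Littelmann's generalization of the Littlewood–Richardson rule. It uses no quivers, buildings, Schubert calculus or earlier saturation theorem, not even the one for $GL(n)$. It gives the following statement, in which $W$ is the Weyl group.

**Theorem 2.** *Let $G$ be connected and semisimple, and suppose $\operatorname{Inv}(N)\ne0$ for some $N\geq1$. Then there are $v_j\in W\lambda^j$, linearly independent roots $\alpha_1,\dots,\alpha_p$ and real numbers $c_1,\dots,c_p$ with*
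$$v_1+\dots+v_r=c_1\alpha_1+\dots+c_p\alpha_p,$$
*such that $\operatorname{Inv}(d)\neq0$ for every positive integer $d$ for which all $dc_k$ are integers.*

**Theorem 2 implies Theorem 1.** The groups $SO(1)$ and $SO(2)$ are tori, and for them the claim is trivial. The other groups are semisimple, with weight lattice $\mathbb Z^n$ and roots among $\pm e_i\pm e_j$, $\pm e_i$, $\pm2e_i$.

Extend $\alpha_1,\dots,\alpha_p$ to a basis $\alpha_1,\dots,\alpha_n$ of $\mathbb R^n$ consisting of roots. Let $f=(f_1,\dots,f_n)$ be the $k$-th vector of the dual basis. A root of one of the listed forms that pairs integrally with $f$ is orthogonal to
$$(\sin2\pi f_1,\dots,\sin2\pi f_n).$$
This vector is therefore orthogonal to every $\alpha_i$, so it is zero. Hence $2f\in\mathbb Z^n$ and $2c_k=(2f,\sum v_j)\in\mathbb Z$. Take $d=2$. ∎

Theorem 2 also gives the factor $k_\Phi$ for every simple group (Section 7).

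### The idea and its sources

Littelmann's rule asks for a closed path in the dominant chamber whose bends satisfy an integrality condition. Shrinking such a path by $N$ loses only the integrality. We move its endpoints slightly, and then maximize $\int|x(t)|^2\,dt$. The maximizer bends along linearly independent roots, so the condition that it closes up determines its bend times and bounds their denominators.

The strategy of passing to an extremal object with generic boundary is the "largest lift" of [KT]. Folding and unfolding of paths are as in [KLM, KM]. An extremal argument for paths appears in [O, §2], where maximizing an area produces linearly independent roots in types A and D. Proposition 5 below is a variant of that argument. In [O] the weights are perturbed to regular ones, and the resulting paths are not required to satisfy Littelmann's chain condition, so the invariants are constructed separately. Our main addition is Lemma 3, which applies to arbitrary weights and shows that extremality already supplies the chain condition.

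## 2. Littelmann's rule

From now on $G$ is connected and semisimple of rank $n$. Let $E$ be the real span of its weights, with a $W$-invariant inner product, and put $\alpha^\vee=2\alpha/(\alpha,\alpha)$. Let $C$ be the closed dominant chamber, and let $z^+$ be the unique point of $Wz\cap C$. A point is *regular* if it is orthogonal to no root.

Let $\lambda$ be a dominant weight and $\xi\in W\lambda$. If $\alpha$ is a positive root with $(\xi,\alpha^\vee)=-m<0$, we call
$$\xi\to s_\alpha\xi=\xi+m\alpha$$
a *step* along $\alpha$ of *size* $m$. Write $\xi<\eta$ if a nonempty sequence of steps leads from $\xi$ to $\eta$. This is the opposite of the Bruhat order on $W/W_\lambda$ [BB, Chapter 2].

Every step lowers the length $\ell(\xi)=\#\{\alpha>0:(\xi,\alpha)<0\}$. A step that lowers it by exactly 1 is a *cover*, written $\xi\lessdot\eta$. Steps along simple roots are covers. We also use the lifting property:

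> **(L)** For a simple reflection $s=s_\sigma$, the maps $\xi\mapsto\min(\xi,s\xi)$ and $\xi\mapsto\max(\xi,s\xi)$ preserve $\le$.

Indeed, a step along $\sigma$ changes neither value, and $s$ carries every other step to a step.

Take a chain $\zeta_0\lessdot\dots\lessdot\zeta_l$ in $W\lambda$, with sizes $q_1,\dots,q_l$, and times $0=a_0\le a_1\le\dots\le a_{l+1}=1$. These data describe the path that starts at 0 and has velocity $\zeta_i$ on $(a_i,a_{i+1})$. An *LS path of shape $\lambda$* is a path described by such data with
$$a_iq_i\in\mathbb Z\qquad(1\le i\le l).$$
To recover Littelmann's wording, discard the covers taken at times 0 and 1, and group the covers taken at one time $a$ into an "$a$-chain".

**Littelmann's rule** [L1]. *The multiplicity of $V_\nu$ in $V_\mu\otimes V_\lambda$ is the number of LS paths $\pi$ of shape $\lambda$ such that $\mu+\pi$ stays in $C$ and ends at $\nu$.*

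By iteration, $\operatorname{Inv}(d)\ne0$ if and only if some concatenation of LS paths of shapes $d\lambda^1,\dots,d\lambda^r$ runs from 0 to 0 inside $C$.

## 3. A lemma on the Bruhat order

Call a pair $\xi<\eta$ in $W\lambda$ an *edge* if there is $H\in E$ such that
$$(H,\xi)=(H,\eta)>(H,\zeta)\qquad\text{whenever }\xi<\zeta<\eta .$$

**Lemma 3.** *If $\xi<\eta$ is an edge, then $\eta-\xi=m\alpha$ for a root $\alpha$ and a positive integer $m$. Moreover, there is a chain of covers from $\xi$ to $\eta$ whose sizes are all divisible by $m$.*

*Proof.* We use induction on $\ell(\xi)$. Since $\xi$ is not dominant, there is a simple root $\sigma$ with $(\xi,\sigma)<0$. Put $s=s_\sigma$.

Suppose first that $(\eta,\sigma)>0$. By (L), $\xi<s\xi\le\eta$ and $\xi\le s\eta<\eta$. If $\eta\neq s\xi$, the edge inequalities for $s\xi$ and $s\eta$ give both $(H,\sigma)<0$ and $(H,\sigma)>0$. So $\eta=s\xi$, and the claim holds.

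Now suppose that $(\eta,\sigma)\le0$. Then $s\xi<s\eta$ by (L). We claim that this pair is an edge, with the vector $sH$. Let $s\xi<\zeta<s\eta$. We must show that $(H,s\zeta)<(H,\xi)$. By (L), $\xi\le\min(\zeta,s\zeta)\le\eta$.

* If $s\zeta\le\zeta$, then $\xi<s\zeta<\eta$, and the inequality holds by hypothesis.
* If $\zeta<s\zeta$, then $\xi<s\xi<\zeta\le\eta$. The edge inequality for $s\xi$ gives $(H,\sigma)<0$, so $(H,s\zeta)<(H,\zeta)\le(H,\xi)$.

By induction, $s\eta-s\xi$ is $m$ times a root, and hence so is $\eta-\xi$. Also, there is a chain $s\xi=\zeta_0\lessdot\dots\lessdot\zeta_l=s\eta$ with sizes divisible by $m$. We transport this chain, in the manner of [L2, §4].

If all $(\zeta_i,\sigma)>0$, applying $s$ raises every length by 1 and gives the required chain. Otherwise let $i$ be the last index with $(\zeta_i,\sigma)\le0$.

* If $i=l$, then $(\zeta_l,\sigma)=0$ and $\zeta_l=\eta$.
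* If $i<l$, then (L) gives $\zeta_i\le s\zeta_{i+1}<\zeta_{i+1}$. So $\zeta_i=s\zeta_{i+1}$, and the cover $\zeta_i\lessdot\zeta_{i+1}$ has size $-(\zeta_i,\sigma^\vee)$.

In both cases $m$ divides $(\zeta_i,\sigma^\vee)$. Since $\zeta_i-\zeta_0$ is $m$ times a sum of roots, $m$ also divides $(\zeta_0,\sigma^\vee)$, which is the size of $\xi\lessdot\zeta_0$. The required chain is
$$\xi\lessdot\zeta_0\lessdot\dots\lessdot\zeta_i\lessdot s\zeta_{i+2}\lessdot\dots\lessdot s\zeta_l=\eta,$$
which stops at $\zeta_i=\eta$ if $i\ge l-1$. ∎

## 4. Unfolding paths

A *path* now means a continuous piecewise linear map $x:[0,r]\to E$ whose velocity on $(j-1,j)$ lies in $W\lambda^j$. It need not start at 0. A *bend* is a non-integer time at which the velocity changes, say from $\xi$ to $\eta$. Its *jump* is $\eta-\xi$.

Denote the bends by $t_k$, their jumps by $b_k$, and the velocity just before time $j$ by $v_j$. Write $\{t\}$ for the fractional part of $t$. If $t$ is neither an integer nor a bend, integration by parts on each unit interval gives
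$$x(t)=x(0)+\sum_{1\le j<t}v_j-\sum_{t_k<t}\{t_k\}\,b_k+\{t\}\,\dot x(t).\tag{1}$$
Likewise,
$$x(r)-x(0)=\sum_{j=1}^r v_j-\sum_k\{t_k\}\,b_k.\tag{2}$$

Call a path *rising* if it lies in $C$ and $\xi<\eta$ at every bend. To deform such paths freely, we replace the constraint of lying in $C$ by an open condition.

For $z\in E$, write $\xi<_z\eta$ if $\eta$ is obtained from $\xi$ by a nonempty sequence of moves $\zeta\mapsto s_\alpha\zeta$, where $\alpha$ is a root with
$$(\zeta,\alpha)<0<(z,\alpha).$$
This relation is $W$-equivariant and open in $z$, and it implies $(z,\eta-\xi)>0$. For $z\in C$ it implies $\xi<\eta$, and for regular $z\in C$ it is equivalent to $\xi<\eta$.

Call a path $x$ *outward* if $\xi<_{x(t)}\eta$ at every bend $t$. Its *folding* is $x^+(t)=x(t)^+$. This is again a path, because the chambers cut each segment of $x$ into finitely many pieces.

**Lemma 4.**

(a) *If $x$ is outward, then $x^+$ is rising. At a bend $t$ of $x^+$ that is not a bend of $x$, the velocity of $x^+$ changes by a sequence of steps along simple roots orthogonal to $x^+(t)$.*

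(b) *Every rising path is the folding of an outward path.*

*Proof.* (a) Fix a non-integer $t$. Applying an element of $W$ to $x$, assume that $z=x(t)\in C$. Let $\xi,\eta$ be the incoming and outgoing velocities of $x$ at $t$, and let $\xi',\eta'$ be those of $x^+$.

The stabilizer $W_z$ is the reflection group whose simple roots form the set $S$ of simple roots orthogonal to $z$ [H, §1.12]. We have $y^+\in W_zy$ for $y$ near $z$, so $\xi'\in W_z\xi$ and $\eta'\in W_z\eta$. Since $x^+$ stays in $C$,
$$(\xi',\sigma)\le0\le(\eta',\sigma)\qquad(\sigma\in S).$$
Thus $\eta'$ is the unique $S$-dominant element of $W_z\eta$. It is reached from $\eta$ by taking steps along roots of $S$ for as long as possible. Similarly, $\xi$ is reached from $\xi'$ by such steps. So $\xi'\le\xi\le\eta\le\eta'$, and both claims follow.

(b) Consider a bend of a rising path $\pi$, at a point $z$, with velocities $\xi<\eta$. We claim that $\xi\le_z w\eta$ for some $w\in W_z$. Follow a sequence of steps from $\xi$ to $\eta$. Suppose that $\xi\le_z w\zeta$ and that the next step is $\zeta\to s_\alpha\zeta$. If $(z,\alpha)>0$, then $w\zeta<_z ws_\alpha\zeta$, and we keep $w$. If $(z,\alpha)=0$, we replace $w$ by $ws_\alpha$. This proves the claim.

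Let $w_1,w_2,\dots$ be the elements so obtained at the successive bends. Put $x(t)=w_1\cdots w_i\,\pi(t)$, where $i$ is the number of bends before $t$. Then $x$ is continuous and outward, and $x^+=\pi$. ∎

## 5. The extremal path

**Proposition 5.** *Suppose there is a rising path from 0 to 0. Then for each $\varepsilon>0$ there is an outward path $x$ with $|x(0)|,|x(r)|<\varepsilon$ and the following properties.*

1. *The jumps of $x$ are linearly independent.*
2. *At each bend $t$ of $x$, the point $x(t)$ is regular, and the incoming and outgoing velocities of $x^+$ form an edge.*

*Proof.* Let $X$ be the set of outward paths with $|x(0)|,|x(r)|<\varepsilon$. It is nonempty by Lemma 4(b). A path remains in $X$ if we keep its sequence of velocities and slightly change its *parameters*, namely $x(0)$ and the bend times. Define the *rank* of a path to be the dimension of the span of its jumps, and let $p$ be the largest rank in $X$.

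**Step 1: generic endpoints.** Call $x\in X$ *special* if its jumps are linearly independent and either it has fewer than $p$ bends or it has a bend at a non-regular point.

A special path has at most $p$ bends, so only finitely many sequences of velocities occur. For each sequence, the pair $(x(0),x(r))$ is an affine function of at most $n+p$ real parameters. Either there are fewer than $n+p$ parameters, or they satisfy one of the affine equations $(x(t_k),\alpha)=0$. Such an equation is nontrivial because it involves $x(0)$. So the endpoint pairs of special paths, together with their $W\times W$-translates, lie in finitely many affine subspaces of dimension less than $n+p$.

On the other hand, vary the parameters of a path of rank $p$. By (2), its endpoint pair sweeps out an open subset of an affine space of dimension $n+p$. Hence there is $y\in X$ such that the set
$$Y=\{x\in X: x(0)\in Wy(0),\ x(r)\in Wy(r)\}$$
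contains no special path.

**Step 2: a maximizer.** Put
$$F(x)=\tfrac12\int_0^r|x(t)|^2\,dt=F(x^+).$$
By Lemma 4, the foldings of the paths in $Y$ are exactly the rising paths from $y(0)^+$ to $y(r)^+$. Such a path is given by a chain in each $W\lambda^j$ and the time, possibly zero, spent at each element of the chain. These data form a closed subset of a finite union of products of simplices. So $F$ attains its maximum on $Y$. Let $x$ be a maximizer.

**Step 3: the jumps are independent.** Move each bend $t_k$ with speed $\delta_k$. That is, writing $a_+=\max(a,0)$, put
$$x_u(t)=x(t)+\sum_k\big[(t-t_k-u\delta_k)_+-(t-t_k)_+\big]\,b_k .$$
For small $u$, the endpoints do not change if $\sum\delta_kb_k=0$. Differentiating $\phi(u)=F(x_u)$ gives
$$\phi'(u)=-\sum_k\delta_k\int_{t_k+u\delta_k}^r(b_k,x_u(t))\,dt,\tag{3}$$
$$\phi''(0)=\sum_k\delta_k^2\,(b_k,x(t_k))+\int_0^r\Big|\sum_{t_k<t}\delta_kb_k\Big|^2dt.\tag{4}$$
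Since $x$ is outward, $(b_k,x(t_k))>0$. So $\phi''(0)>0$ unless all $\delta_k$ vanish.

A nontrivial relation $\sum\delta_kb_k=0$ would give $x_u\in Y$ for small $u$ of both signs, contradicting maximality. This proves property 1. Since $x$ is not special, it has exactly $p$ bends, all at regular points.

**Step 4: each bend is an edge.** Fix a bend $t_k$, with velocities $\xi,\eta$. Applying an element of $W$ to $x$, assume that $z=x(t_k)$ lies in the interior of $C$. Then $x=x^+$ near $t_k$.

Put $P_i=\int_{t_i}^rx(t)\,dt$. By independence of the jumps, there is $P\in E$ with $(P,b_i)=(P_i,b_i)$ for all $i$. The vector $H=P_k-P$ satisfies $(H,\xi)=(H,\eta)$.

Let $\xi<\zeta<\eta$, so that $\xi<_z\zeta<_z\eta$. List the bend $t_k$ twice, first with jump $\zeta-\xi$ and then with jump $\eta-\zeta$. Formulas (3) and (4) hold for this longer list, and both new jumps pair positively with $z$. If the second copy has greater speed than the first, then for small $u>0$ the path $x_u$ lies in $X$ and has a short new segment of velocity $\zeta$.

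This path has rank at most $p$, so $\eta-\zeta$ lies in the span of $b_1,\dots,b_p$. Write $\eta-\zeta=-\sum_i\delta_ib_i$. Give the two copies of $t_k$ the speeds $\delta_k$ and $\delta_k+1$, and give every other bend $t_i$ the speed $\delta_i$. The endpoints are then fixed, so $x_u\in Y$ for small $u\ge0$.

Since $\phi''(0)>0$, maximality forces $\phi'(0)<0$. By (3),
$$0>\phi'(0)=-\sum_i\delta_i(b_i,P_i)-(\eta-\zeta,P_k)=(\eta-\zeta,P-P_k)=(H,\zeta)-(H,\eta).$$
So $\xi<\eta$ is an edge. ∎

## 6. Proof of Theorem 2

Since $\operatorname{Inv}(N)\ne0$, some concatenation of LS paths of shapes $N\lambda^1,\dots,N\lambda^r$ runs from 0 to 0 inside $C$. Dividing it by $N$ gives a rising path from 0 to 0.

For $\varepsilon>0$, take $x$ as in Proposition 5. By Lemma 3, its jumps are $b_k=m_k\alpha_k$, with positive integers $m_k$ and linearly independent roots $\alpha_k$. Refine each bend of $x^+$ into covers as follows.

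* At a bend $t_k$ of $x$, use the chain of Lemma 3, whose sizes are divisible by $m_k$.
* At any other bend, use the simple steps of Lemma 4(a).

The $j$-th piece of $x^+$ is now described, up to translation, by a chain of covers in $W\lambda^j$ and a list of times in $[0,1]$, as in Section 2.

There are only finitely many possibilities for the chains and for the $v_j$, $\alpha_k$ and $m_k$. Let $\varepsilon\to0$ along a sequence on which these data are constant and all the times converge. Then $x^+$ tends to a path $\pi$ from 0 to 0 inside $C$, described by the same chains and the limiting times. Put $c_k=\lim\{t_k\}m_k$. Passing to the limit in (2) gives
$$\sum_jv_j=\sum_kc_k\alpha_k .$$

Suppose that all $dc_k$ are integers. Consider a cover of size $q$ that $x^+$ takes at time $t$. We claim that $d\{t\}q$ tends to an integer.

If $t=t_k$, this holds because $m_k$ divides $q$.

Otherwise the cover is $\zeta\lessdot s_\sigma\zeta$ with $(x^+(t),\sigma)=0$. All reflections used at this bend fix $x^+(t)$. Hence there is $w\in W$ with $wx(t)=x^+(t)$ and $w\dot x(t)=\zeta$. The root $\beta=w^{-1}\sigma$ satisfies $(x(t),\beta^\vee)=0$ and $(\dot x(t),\beta^\vee)=-q$. Pairing (1) with $d\beta^\vee$ gives
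$$d\{t\}q=d\,(x(0),\beta^\vee)+d\sum_{1\le j<t}(v_j,\beta^\vee)-\sum_{t_k<t}d\{t_k\}m_k\,(\alpha_k,\beta^\vee).$$
The first term tends to 0 and the second is an integer. In the third, each $(\alpha_k,\beta^\vee)$ is a bounded integer and each $d\{t_k\}m_k$ tends to an integer. This proves the claim.

Multiplication by $d$ takes a cover of size $q$ in $W\lambda^j$ to a cover of size $dq$ in $W(d\lambda^j)$. So the claim says that $d\pi$ is a concatenation of LS paths of shapes $d\lambda^1,\dots,d\lambda^r$. It runs from 0 to 0 inside $C$, and therefore $\operatorname{Inv}(d)\ne0$. This proves Theorem 2, and with it Theorem 1. ∎

## 7. Other groups

This section is not needed for Theorem 1.

**Corollary 6.** *Let $G$ be connected and almost simple. Let $h_1,\dots,h_n$ be the coefficients of its highest root, and let $k_\Phi$ be their least common multiple. Suppose that $\sum\lambda^j$ lies in the root lattice $Q$ and that $\operatorname{Inv}(N)\ne0$ for some $N\ge1$. Then $\operatorname{Inv}(h)\neq0$ for some $h\in\{1,h_1,\dots,h_n\}$, and $\operatorname{Inv}(k_\Phi)\ne0$.*

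*Proof.* In Theorem 2, the vector $v=\sum v_j$ lies in $Q$, so the $c_k$ are rational. Let $d$ be their least common denominator. They generate a cyclic subgroup of order $d$ in $\mathbb Q/\mathbb Z$. Extend the $\alpha_k$ to a basis of $E$ consisting of roots. Then some integer combination $f$ of the dual basis makes the denominator of $(f,v)$ exactly $d$.

We finish as in [KLM, §7.1]. The point $f$ pairs integrally with $n$ independent roots, so it is a vertex of the affine Coxeter arrangement. The affine Weyl group moves it to a vertex of the fundamental alcove. That vertex is 0 or $\omega_i^\vee/h_i$, where $\omega_i^\vee$ is a fundamental coweight [H, §§4.8–4.9]. So $hf$ pairs integrally with $Q$ for some $h\in\{1,h_1,\dots,h_n\}$. Hence $d$ divides $h$, and Theorem 2 applies to both $h$ and $k_\Phi$. ∎

In type A this is the Knutson–Tao theorem. For $E_6$, $E_7$, $E_8$ and $F_4$ it gives the factors 6, 12, 60 and 12. The best earlier factors we know of are 36, 144 and 3600 from [KM], and 72 for $F_4$ from [KM] together with [HS, Theorem 1.2].
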